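# The Eisenbud–Harris conjecture in linear degree, via Steiner bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eisenbud and Harris conjectured in 1982 that a curve of degree $d\ge 2r+2\alpha-1$ in $\mathbb P^r$ with genus greater than $\pi_\alpha(d,r)$ lies on a surface of degree at most $r+\alpha-2$. They proved this for $d$ exponential in $r$. We prove it for $1\le\alpha\le r-2$ whenever $d\ge 7000\alpha$. The proof extends to Steiner bundles of higher rank the theorem of Vallès and Ancona–Ottaviani that many unstable hyperplanes force a curve of them. It also gives Freiman's $3k-4$ theorem modulo a prime for sets of density at most $1/7000$.

## 1. Introduction

We work over an algebraically closed field $\mathbb K$ of characteristic $0$. Curves are reduced.

Consider a Steiner bundle $\mathcal S$ on $\mathbb P^n$, given by
$$0\to\mathcal S^*\to\mathcal O^{\,n+k+g}\to\mathcal O(1)^k\to0 .$$
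Ancona and Ottaviani [AO] study the case $g=0$. There, $n+k+2$ unstable hyperplanes force a rational normal curve of unstable hyperplanes ([V]; [AO, §5]). This is a bilinear form of Castelnuovo's lemma, which underlies the classification of curves of maximal genus. The corresponding question for $g>0$ leads to the central conjectures of Castelnuovo theory.

### The conjectures

For $1\le\alpha\le r-2$, write $d-1=\lambda(r-1+\alpha)+\varepsilon$ with $0\le\varepsilon<r-1+\alpha$. Put
$$\mu=\max\Big(0,\Big\lfloor\frac{\alpha-r+2+\varepsilon}{2}\Big\rfloor\Big),\qquad \pi_\alpha(d,r)=\binom\lambda2(r-1+\alpha)+\lambda(\varepsilon+\alpha)+\mu .$$
We state the conjectures of Eisenbud and Harris [EH] as in [P, §2].

**Conjecture 1.** An irreducible nondegenerate curve in $\mathbb P^r$ of degree $d\ge2r+2\alpha-1$ and arithmetic genus greater than $\pi_\alpha(d,r)$ lies on a surface of degree at most $r+\alpha-2$.

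Let $h_\Gamma$ be the Hilbert function of a finite nondegenerate set $\Gamma\subset\mathbb P^n$. The set is in *uniform position* if subsets of equal size have equal Hilbert functions. It is in *symmetric position* if it is defined over a subfield whose Galois group acts on it as the full symmetric group. Symmetric position implies uniform position. It holds for the generic hyperplane section of an irreducible curve.

**Conjecture 2.** Let $1\le m\le n-2$. If $\Gamma\subset\mathbb P^n$ consists of $d\ge2n+2m+1$ points in symmetric position and $h_\Gamma(2)=2n+m$, then $\Gamma$ lies on a curve of degree at most $n+m-1$.

### Previous results

- Conjecture 2 is due to Castelnuovo for $m=1$, to Fano and Eisenbud–Harris for $m=2$, and to Petrakiev [P] for $m=3,4$. Li and Yuan [LY] recently analysed $m=2$ under weaker hypotheses.
- Conjecture 1 is known for $\alpha=1$ [EH] and for $\alpha=2$, $r\ge8$ [P]. The paper [P] also treats $\alpha=3,4$ in short ranges of $d$.
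- For general $\alpha$, Eisenbud and Harris proved Conjecture 1 for $d\ge d_0(r)$, where $d_0(r)=2^{r+1}$ for $r\ge8$.

See also [Ci], [EGH] and [R]. The recently announced proof [O] of the Eisenbud–Green–Harris conjecture concerns a different statement, which does not involve uniform position. We do not use it.

### New results

**Theorem A.** *Conjecture 1 holds whenever $d\ge7000\alpha$. In particular, it holds for all $1\le\alpha\le r-2$ when $d\ge7000r$, and in the entire conjectured range of $d$ when $r\ge3500\alpha$.*

Thus for each $\alpha$ only finitely many pairs $(d,r)$ remain. We do not settle the range $d<7000\alpha$, and we have not optimized the constant.

Call $\Gamma\subset\mathbb P^n$ *homogeneous* if the semilinear automorphisms of $\mathbb P^n$ that preserve $\Gamma$ act transitively on it. Sets in symmetric position are homogeneous.

**Theorem B.** *Let $\Gamma\subset\mathbb P^n$ consist of $d$ points with $h_\Gamma(2)=2n+m$, where $1\le m\le n-1$.*

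1. *Suppose $\Gamma$ is homogeneous and in uniform position, and $d\ge\max(2n+2m+1,\,7000m)$. Then $\Gamma$ lies on an irreducible curve of degree at most $n+m-1$. In particular, Conjecture 2 holds whenever $d\ge7000m$.*
2. *Suppose only that $\Gamma$ is in linearly general position, and that $d\ge2n+2+2300m$. Then such a curve contains all but at most $2300m$ points of $\Gamma$.*

Exceptional points can occur in (2): consider many points on a rational normal curve together with one general point.

**Theorem C.** *Let $p$ be prime and let $\Lambda\subset\mathbb Z/p$ satisfy $|\Lambda|=k$ and $|\Lambda+\Lambda|=2k-1+g\le3k-4$. Suppose that $|\Lambda+\Lambda|\le p-g-2$, $g\ge0$, and $p\ge7000(g+1)$. Then $\Lambda$ lies in an arithmetic progression with $k+g$ terms. In particular, this holds whenever $|\Lambda+\Lambda|\le3k-4$ and $k\le p/7000$.*

For the full range $|\Lambda+\Lambda|\le3k-4$, the previous density bound was $k<p/10^{215}$, due to Green and Ruzsa [GR]. For smaller doubling constants, where other density bounds are available, see [LS] and [Gr]. A function field analogue is proved in [CZ].

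### The bilinear theorem

Let $\Gamma$ be a set of $d$ elements. A subspace $A\subset\mathbb K^\Gamma$ of dimension $a$ is *MDS* if it restricts isomorphically to any $a$ coordinates. Write $\mathbb P_A$ for the space of lines in $A^*$. Then MDS means that evaluation puts $\Gamma$ in linearly general position in $\mathbb P_A$.

For subspaces $A,B$ of dimensions $a,b$, let $AB$ be the span of their pointwise products. Let
$$Y=Y(A,B)\subset\mathbb P_A\times\mathbb P_B$$
be the scheme cut out by the bilinear forms in $\ker(A\otimes B\to AB)$. It is a linear section of the Segre variety. If $A,B$ are MDS and $a,b\ge2$, it contains $\Gamma$.

An irreducible curve $X\subset Y$ is *spanning* if both projections $X_A\subset\mathbb P_A$ and $X_B\subset\mathbb P_B$ are nondegenerate. For an integer $g\ge0$, consider the condition
$$\dim AB\le a+b-1+g,\qquad a,b\ge g+2,\qquad a+b\ge2g+5.\tag{$*$}$$
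From now on $m=g+1$.

**Theorem D.** *Let $A,B$ be MDS and satisfy $(*)$, and let $d\ge a+b+2300m$. Then $Y$ contains a unique spanning curve $X$. It contains all but at most $2300m$ points of $\Gamma$, and*
$$\deg X_A\le a-1+g,\qquad \deg X_B\le b-1+g.$$

For the Steiner bundle $\mathcal S$ above, a hyperplane $\{H=0\}$ is unstable when some nonzero combination of the columns of the defining matrix has the form $i\otimes H$ [AO, §3]. Suppose there are $d$ such tensors, with the $i$'s and the $H$'s each in linearly general position. Theorem D, with $a=k$ and $b=n+1$, then produces a curve of unstable hyperplanes of degree at most $n+g$.

The main step, in §3, treats $(a,b)=(g+2,g+3)$. Bézout's theorem gives only an exponential bound on the number of isolated points of $Y$. We show instead that isolated points in $\Gamma$ yield many independent forms of the fixed degree $7$, and that Plünnecke's inequality allows only $O(m)$ such forms. We then use the two operations central to [AO]: elementary transformations (§4) and the Gale transform (§5).

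## 2. Curves in $Y$

Write $A(-Z)$ for the subspace of $A$ vanishing on a set $Z$. We use three standard facts about an MDS space $A$.

- A nonzero subspace of codimension $j$ has at most $j$ common zeros in $\Gamma$.
- For $Z\subset\Gamma$, the space $A(-Z)$ is MDS on $\Gamma\setminus Z$.
- The orthogonal complement $A^\perp\subset\mathbb K^\Gamma$ is MDS.

We also use Hopf's lemma [ACGH, III.1]: a bilinear map without zero divisors, on nonzero spaces of dimensions $a$ and $b$, has image spanning at least $a+b-1$ dimensions.

In §§2–4, $A$ and $B$ are always nonzero subspaces of MDS spaces whose dimensions sum to at most $d$. Their multiplication therefore has no zero divisors, and
$$\delta(A,B):=\dim AB-a-b+1\ge0 .$$

The scheme-theoretic fibre of $Y\to\mathbb P_B$ over $x$ is the projective space of $(AB/A\cdot B(-x))^*$. Call $x$ *special* if this fibre has positive dimension. Define special points of $\mathbb P_A$ in the same way.

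**Lemma 1.** *If $x_1,\dots,x_j\in\mathbb P_B$ are independent special points, then*
$$\dim A\cdot B(-x_1-\dots-x_j)\le\dim AB-2j.$$
*Under $(*)$, the special points in either factor span a space of vector dimension at most $g$.*

*Proof.* Each $x_i$ gives two independent functionals $\xi\otimes x_i$ on $AB$. All $2j$ functionals are independent, and they vanish on the displayed product. Under $(*)$, taking $j=g+1$ would give nonzero spaces with $\delta<0$. ∎

The next lemma is Castelnuovo's classical argument.

**Lemma 2.** *Under $(*)$, $Y$ contains at most one spanning curve $X$. It is birational to both projections, and $\deg X_A\le a-1+g$, $\deg X_B\le b-1+g$.*

*Proof.* We may assume $b\ge g+3$ and $\mathbb K=\mathbb C$. Let $X$ be a finite nonempty union of spanning curves. By Lemma 1, both projections are injective on $X$ outside a finite set. Let $E\subset X$ be the zero set of a general $\beta\in B$.

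The monodromy group of $E$ is the product of the symmetric groups attached to the components. Indeed, it surjects onto each factor by the uniform position theorem [ACGH, III.1]. The components of $X_B$ have distinct dual hypersurfaces, and a loop around a general point of one gives a transposition in that factor alone.

It follows that any $b-1$ or fewer points of $E$ form a general tuple on the components containing them. Therefore
$$\text{any }b-1\text{ points of }E\text{ are independent in }\mathbb P_B,\text{ and any }g+2\text{ are independent in }\mathbb P_A.\tag{1}$$

Suppose $E$ contains $b+g$ points. Each can be separated from the others by a product of an element of $B$ vanishing at $b-2$ of them and an element of $A$ vanishing at $g+1$ of them. So these points impose independent conditions on $AB$. But $A\beta$ vanishes on $E$, so $E$ imposes at most $b-1+g$ conditions. Hence
$$|E|\le b-1+g<2(b-1).$$
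Each component contributes at least $b-1$ points, so $X$ is irreducible.

If $a\ge g+3$, the bound on $\deg X_A$ follows by symmetry. If $a=g+2$, let $E$ be the zero set of a general element of $A$. Any $g+1$ points of $E$ are general on $X$. Since $g+1\le b-2$, their span in $\mathbb P_B$ contains no other point of $X_B$, by the general position theorem [ACGH, III.1]. So (1) holds with $A$ and $B$ exchanged, and the same argument applies. ∎

The scheme $Y$ may have other components of positive dimension. They contain few points of $\Gamma$.

**Lemma 3.** *Let $A,B$ be MDS and satisfy $(*)$. There is an open set $U\subset Y$ that contains all but at most $3g$ points of $\Gamma$ and meets at most one irreducible curve of $Y$.*

*Proof.* Let $Y^0$ be the complement in $Y$ of the preimage of the span of the special points of $\mathbb P_A$. It omits at most $g$ points of $\Gamma$, and it injects into $\mathbb P_A$.

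Take nonzero subspaces $A'\subset A$ and $B'\subset B$, of dimensions $a',b'$. Put $g'=\delta(A',B')$, and let $U$ be $Y^0$ minus the base loci of $A'$ and $B'$. Call $(A',B')$ *admissible* if:

1. $a',b'\ge g'+2$;
2. $(a-a')+(b-b')\le2(g-g')$;
3. at least one of the maps $U\to\mathbb P_{A'}$, $U\to\mathbb P_{B'}$ is injective.

The pair $(A,B)$ is admissible. Choose an admissible pair with $g'$ minimal. By condition 2, $U$ omits at most $3g$ points of $\Gamma$, and $a'+b'\ge2g'+5$.

*Both maps in condition 3 are injective.* Suppose the first is injective and the second is not. Then $\mathbb P_{B'}$ has a special point $x$. By Lemma 1, $(A',B'(-x))$ is admissible with smaller $\delta$, a contradiction. The other case is symmetric.

*Every irreducible curve $X$ meeting $U$ maps to a spanning curve of $Y(A',B')$.* Let $a_X,b_X$ be the dimensions of the restrictions of $A',B'$ to $X$. Both are at least $2$, by injectivity. By Hopf's lemma on $X$, the restriction of $A'B'$ has dimension at least $a_X+b_X-1$. So if $B'(-X)\ne0$, then
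$$0\le\delta(A',B'(-X))\le g'-a_X+1 .$$
This gives $a_X<a'$, so $A'(-X)\ne0$. By symmetry, if either of these spaces is nonzero then both are.

Suppose both are nonzero. Exchanging the factors if necessary, we may assume that either $a_X<b_X$, or $a_X=b_X$ and $a'\ge g'+3$. Then
$$g'':=\delta(A'(-X),B')\le g'-b_X+1<g'.$$
In both cases $a'-a_X\ge g''+2$. Moreover $a_X\le2(b_X-1)\le2(g'-g'')$, and $B'$ still defines an injective map. So $(A'(-X),B')$ is admissible, a contradiction.

Distinct curves meeting $U$ have distinct images. Lemma 2, applied to $(A',B')$ with $g'$ in place of $g$, finishes the proof. ∎

## 3. A linear bound for isolated points

In this section $A,B$ are MDS, $\{a,b\}=\{g+2,g+3\}$, and $M=AB$ has dimension at most $3g+4=3m+1$. Put
$$s=\lfloor g/2\rfloor+1 .$$

**Lemma 4.** *At most $4g$ points $z\in\Gamma$ have $\dim T_zY\ge2$.*

*Proof.* Assume $b=g+3$. Discard the at most $g$ points lying over special points of $\mathbb P_B$. At the remaining points, $T_zY$ injects into the tangent space of $\mathbb P_B$.

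Suppose $3g+1$ remaining points have $\dim T_zY\ge2$. At each, a two-dimensional subspace of $T_zY$ defines a subscheme $N_z\subset Y$ of length $3$, which spans a plane $\Pi_z\subset\mathbb P_B$.

Among these points choose $z_1,\dots,z_{g+1}$ successively, so that $\Pi_{z_i},z_{i+1},\dots,z_{g+1}$ are independent for each $i$. This is possible. After $j\le g$ choices, each span $\langle\Pi_{z_i},z_{i+1},\dots,z_j\rangle$ is a proper subspace and contains at most two unchosen points of $\Gamma$. So at most $3j$ points are unavailable.

Put $Z_i=\{z_{i+1},\dots,z_{g+1}\}$. The product $A(-Z_i)B(-Z_i)$ surjects onto $H^0(\mathcal O_{N_{z_i}})$ and vanishes on $N_{z_j}$ for $j>i$. Hence $M$ surjects onto $\bigoplus_iH^0(\mathcal O_{N_{z_i}})$. The kernel contains $A(-Z_0)B(-Z_0)$, so
$$\dim M\ge3(g+1)+\big(a+b-2(g+1)-1\big)=a+b+g.$$
This is a contradiction. ∎

**Lemma 5.** *Let $T_1,T_2\subset\Gamma$ each have at least $6m$ elements. Then there is an $s$-element set $Z$ such that either*

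- *$Z\subset T_1$ and $A\cdot B(-Z)=M(-Z)$, or*
- *$Z\subset T_2$ and $A(-Z)\cdot B=M(-Z)$.*

*Proof.* Assume $(a,b)=(g+2,g+3)$, and suppose both alternatives fail.

Starting from the empty set, add points of $T_1$ one at a time, preserving the equality $A\cdot B(-Z)=M(-Z)$ for as long as possible. The process stops with $|Z|\le g/2$. Every $z\in T_1\setminus Z$ then gives a special point of $\mathbb P_{B(-Z)}$ for the pair $(A,B(-Z))$. Choose a line $\ell_z\subset\mathbb P_A$ in its fibre.

Choose distinct points $y_1,\dots,y_g\in T_2\setminus Z$ at random, and fix $z$. If $i<g$ and $\ell_z$ misses $\langle y_1,\dots,y_i\rangle$, then the proper subspace $\langle\ell_z,y_1,\dots,y_i\rangle$ contains at most two further points of $\Gamma$. There are at least $4g+6$ choices at each step. So $\ell_z$ misses $\langle y_1,\dots,y_g\rangle$ with probability greater than $1/2$. Since $|T_1\setminus Z|\ge2b$, we can fix the $y_i$ so that this happens for at least $b$ values of $z$.

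Let $P=A(-y_1-\dots-y_g)$, of dimension $2$. Choose $b-|Z|$ of these values of $z$. Their evaluations form a basis of $B(-Z)^*$, and each $\ell_z$ restricts onto $P^*$. The functionals $\xi\otimes\mathrm{ev}_z$, for $\xi\in\ell_z$, thus span $(P\otimes B(-Z))^*$. They factor through multiplication, so $P\otimes B(-Z)\to M$ is injective. Also $PB\to\mathbb K^Z$ is onto. Hence
$$\dim PB\ge2(b-|Z|)+|Z|=2g+6-|Z|.$$

Now build $Z'\subset\{y_1,\dots,y_g\}$ in the same way, preserving $A(-Z')\cdot B=M(-Z')$. The process stops with $|Z'|\le g/2$. The remaining $y_i$ are independent special points of $\mathbb P_{A(-Z')}$. By Lemma 1,
$$\dim PB\le\dim M-|Z'|-2(g-|Z'|)\le g+4+|Z'| .$$
The two bounds give $|Z|+|Z'|\ge g+2$, a contradiction. ∎

Let $\Gamma_0$ be the set of $z\in\Gamma$ that are isolated in $Y$ and have $\dim T_zY\le1$. Put
$$R=\prod_{z\in\Gamma_0}\mathcal O_{Y,z}.$$
Each factor has the form $\mathbb K[t]/(t^\nu)$, so the socle of $R$ is isomorphic to $\mathbb K^{\Gamma_0}$. Dehomogenizing by general elements of $A$ and $B$, we map bihomogeneous forms to $R$.

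The next lemma is the heart of the proof. Its point is that the degree $7$ does not depend on $g$.

**Lemma 6.** *Let $Z\subset\Gamma_0$ have $s$ elements and satisfy $A\cdot B(-Z)=M(-Z)$. Then some form in $\mathrm{Sym}^7A$ maps to a nonzero element of the socle of $R$ supported on $Z$.*

*Proof.* Put $A'=A(-Z)$ and $B'=B(-Z)$, of dimensions $a'=a-s$ and $b'=b-s$. Let $e=\min(3,b')$, and let $W$ be spanned by general elements $w_1,\dots,w_e\in B'$. Let $I\subset\mathrm{Sym}(A\oplus B)$ be the ideal generated by the bilinear equations of $Y$.

**Step 1. There are $z\in Z$ and $u\in A$ with $u(z)\ne0$ and $uB'\subset AW$.**

This is trivial if $b'\le2$, since then $W=B'$. Suppose $e=3$, and consider
$$\phi\colon A^{\oplus3}\to M(-Z),\qquad(u_1,u_2,u_3)\mapsto\textstyle\sum u_iw_i .$$

First, $\dim A'W\ge a'+b'-1$. By semicontinuity, it suffices to check this when $w_1\ne0$ vanishes on a set $S$ of $b'-1$ further points and $w_2$ vanishes nowhere on $S$. Then $w_1A'$ has dimension $a'$ and vanishes on $S$. Moreover $w_2A'$ surjects onto $\mathbb K^S$, because $|Z|+|S|=b-1\le a$.

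If $\ker\phi$ were contained in $A'^{\oplus3}$, we would get
$$3a-(a+b'-1+g)\le\dim\ker\phi\le3a'-(a'+b'-1).$$
This says $2s\le g$, which is false. So there is a relation
$$F_1=\textstyle\sum u_i\otimes w_i\in I$$
in which some coefficient $u=u_i$ is nonzero at some $z\in Z$.

We now use a standard generic-rank argument. Since $(w_i)$ is general, the kernels of $\phi$ form a vector bundle near $(w_i)$. The relation therefore extends to first order in every direction $(w_i')\in B'^{\oplus3}$. Differentiating gives $\sum u_iw_i'\in AW$. In particular $uB'\subset AW$.

**Step 2. Elimination of all but $e$ variables at $z$.**

For $y\in Z$, choose $v_y\in B$ equal to $1$ at $y$ and to $0$ on the rest of $Z$. If $\alpha\in A(-y)$, then $\alpha v_y\in M(-Z)=AB'$. We can thus choose relations, linear in $\alpha$,
$$\rho_{\alpha,y}=\alpha\otimes v_y-f_{\alpha,y}\in I,\qquad f_{\alpha,y}\in A\otimes B'.$$
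These relations and $I\cap(A\otimes B')$ generate $I$. Indeed, evaluating any bilinear relation at $y$ shows that its coefficient of $v_y$ lies in $A(-y)$.

Let $\mathcal O$ be the local ring of $\mathbb P_A\times\mathbb P_B$ at $z$. It is regular of dimension $a+b-2$. Consider the following elements of $I$.

- (a) The $\rho_{\alpha,z}$, for $\alpha$ in a basis of $A(-z)$.
- (b) For each $y\in Z\setminus\{z\}$, one relation $\rho_{\alpha_y,y}$ with $\alpha_y(z)\ne0$.
- (c) For $\beta$ in a basis of a complement of $W$ in $B'$, a relation $u\otimes\beta-h_\beta$ with $h_\beta\in A\otimes W$, given by Step 1.

There are $(a-1)+(s-1)+(b'-e)=a+b-2-e$ of them. Together with $w_1,\dots,w_e$ they generate the maximal ideal of $\mathcal O$: (c) gives all of $B'$, then (b) gives the $v_y$ with $y\ne z$, and (a) gives $A(-z)$. So the quotient $\mathcal O'$ of $\mathcal O$ by (a), (b), (c) is regular, with regular parameters $w_1,\dots,w_e$.

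Let $J$ be the image of $I$ in $\mathcal O'$. We claim that $J$ is generated by
$$I\cap(\mathrm{Sym}^3A\otimes W).\tag{2}$$
The relations $\rho_{\alpha,z}$ vanish in $\mathcal O'$. For $y\ne z$, the relation $\rho_{\alpha,y}$ is a unit multiple, in $\mathcal O'$, of
$$\alpha_y\rho_{\alpha,y}-\alpha\rho_{\alpha_y,y}\in I\cap(\mathrm{Sym}^2A\otimes B').$$
Multiplying an element of $I\cap(A\otimes B')$ by the unit $u$ puts it in this same space. Finally, multiplying by $u$ and subtracting multiples of (c) carries this space into (2). This proves the claim.

**Step 3. A determinant.**

The ring $\mathcal O'/J=\mathcal O_{Y,z}\cong\mathbb K[t]/(t^\nu)$ is a complete intersection. So $J$ is minimally generated by $e$ elements. By Nakayama's lemma, we may take generators
$$F_i=\textstyle\sum_jc_{ij}w_j\in I\qquad(1\le i\le e)$$
from (2). If $e=3$, we may instead take the first generator to be the relation $F_1$ of Step 1, since it does not lie in the square of the maximal ideal.

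Then $\Delta=\det(c_{ij})$ is a form in $\mathrm{Sym}\,A$, of degree $1+3+3=7$ if $e=3$ and of degree at most $6$ otherwise.

We use the following standard fact [BH, Cor. 2.3.10]. If $w_1,\dots,w_e$ are regular parameters of a regular local ring and the $F_i=\sum c_{ij}w_j$ form a regular sequence of length $e$, then $\det(c_{ij})$ generates the socle of the quotient. Thus $\Delta\ne0$ in $\mathcal O_{Y,z}$.

By Cramer's rule, $\Delta w_1\in I$. At each point of $\Gamma_0\setminus Z$, the general element $w_1$ is a unit, so $\Delta$ is zero in the local ring. At each $y\in Z$, relations (a) and (b), written at $y$, show that $B'$ generates the maximal ideal of $\mathcal O_{Y,y}$. This ideal is principal, so the general element $w_1$ generates it. Hence $\Delta$ lies in the socle there.

If $\Delta$ has degree less than $7$, multiply it by a power of a general element of $A$. ∎

The next lemma is a linear Plünnecke inequality. The proof is Petridis's [Pe]; for linear versions see also [Le].

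**Lemma 7.** *Let $A$ and $B\ne0$ be finite-dimensional subspaces of a commutative algebra, with $\dim AB\le\kappa\dim B$. Then there is a nonzero subspace $B_0\subset B$ with $\dim A^jB_0\le\kappa^j\dim B_0$ for all $j$.*

*Proof.* Choose $B_0\ne0$ minimizing $\kappa_0=\dim AB_0/\dim B_0$. Then $\kappa_0\le\kappa$. It suffices to prove
$$\dim GAB_0\le\kappa_0\dim GB_0$$
for every finite-dimensional subspace $G$. We use induction on $\dim G$.

Let $G'=G+\mathbb Kx$ and $B_1=\{\beta\in B_0:x\beta\in GB_0\}$. Then $\dim G'B_0/GB_0=\dim B_0-\dim B_1$. Since $xAB_1\subset GAB_0$, minimality gives
$$\dim G'AB_0/GAB_0\le\dim AB_0-\dim AB_1\le\kappa_0(\dim B_0-\dim B_1).$$
This completes the induction. ∎

**Proposition 8.** *In the setting of this section, let $d\ge a+b+2300m$. Then $Y$ contains a spanning curve through all but at most $2200m$ points of $\Gamma$.*

*Proof.* Suppose $|\Gamma_0|\ge2193m$. Then $A$ and $B$ embed in $R$, and their product in $R$ is a quotient of $M$. Let $\Sigma_A$ and $\Sigma_B$ be the intersections of the socle with the images of $\mathrm{Sym}^7A$ and $\mathrm{Sym}^7B$.

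Apply Lemma 7 in $R$, with $\kappa=(3m+1)/b\ge1$. A general $\beta\in B_0$ vanishes at no more than $b-\dim B_0$ points of $\Gamma_0$. Multiplication by $\beta$ therefore maps $\Sigma_A$ into $A^7B_0$ with kernel of dimension at most $b-\dim B_0$. Hence
$$\dim\Sigma_A\le\kappa^7\dim B_0+b-\dim B_0\le\kappa^7b\le\frac{(3m+1)^7}{(m+1)^6}\le3^7m=2187m.$$
The last inequality uses $(3m+1)^2\le9m(m+1)$.

Remove from $\Gamma_0$ a set of $\dim\Sigma_A$ coordinates on which $\Sigma_A$ restricts injectively. What remains is a set $T_1$ of at least $6m$ points that supports no nonzero element of $\Sigma_A$. In the same way we obtain $T_2$ for $\Sigma_B$. Lemma 5 now gives a set $Z$ contradicting Lemma 6, applied either to $(A,B)$ or to $(B,A)$.

So $|\Gamma_0|<2193m$. By Lemma 4, fewer than $2197m$ points of $\Gamma$ are isolated in $Y$. Every other point lies on an irreducible curve in $Y$. By Lemma 3, a single irreducible curve contains all but at most $2200m$ points of $\Gamma$. It contains more than $a+b$ of them, so it is spanning. ∎

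## 4. Proof of Theorem D

Passing from $B$ to $B(-y)$ is an elementary transformation in the sense of [AO, §3]. It preserves the first inequality of $(*)$. We show that a curve can be lifted back through it.

**Lemma 9.** *Let $A,B$ be MDS with $\delta(A,B)\le g$, and let $y\in\Gamma$ and $B'=B(-y)$. Suppose $(A,B')$ satisfies $(*)$, and that $Y(A,B')$ has a spanning curve $X'$ through $N\ge a+b+5g$ points of $\Gamma\setminus\{y\}$. Then $Y(A,B)$ has a spanning curve $X$ with $X_A=X'_A$.*

*Proof.* Let $\widetilde X$ be the normalization of $X'$, with hyperplane bundles $L_A,L_B$. By Lemma 2,
$$\deg L_A\le a-1+g,\qquad\deg L_B\le b-2+g.$$
Choose a point of $\widetilde X$ over each of the $N$ points, and call this set $S$.

Write $B=B'\oplus\mathbb Kv$, and put $A_0=\{\alpha\in A:\alpha v\in AB'\}$. Hopf's lemma gives $\dim AB/AB'\le g+1$. Hence
$$a_0:=\dim A_0\ge a-g-1\ge1 .$$
Choose a basis $\alpha_1,\dots,\alpha_{a_0}$ of $A_0$ dual to $a_0$ points of $S$. Regard $f_i=\alpha_iv\in AB'$ as a section of $L_A\otimes L_B$.

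For $i\ne j$, the section $\alpha_jf_i-\alpha_if_j$ vanishes on $S$, and doubly at the other $a_0-2$ chosen points. It thus has at least $N+a_0-2\ge2a+b+4g-3$ zeros. Its degree is at most $2a+b+3g-4$, so it is zero.

Hence $\tilde v=f_i/\alpha_i$ is independent of $i$. It is a section of $L_B(D)$, where $D$ is the base divisor of $A_0$, and
$$\deg D\le\deg L_A-(a_0-1)\le2g+1 .$$
It agrees with $v$ on $S$ outside the common zeros of $A_0$, which number at most $g+1$.

Now take any bilinear relation $\alpha\otimes v+f$, with $f\in A\otimes B'$. The section $\alpha\tilde v+f$ of $L_A\otimes L_B(D)$ has degree at most $a+b+4g-2$. It has at least $N-g-1\ge a+b+4g-1$ zeros, so it vanishes.

Thus $A$ and $(B',\tilde v)$ map $\widetilde X$ into $Y(A,B)$. The image contains at least $a+b-1$ points of $\Gamma$, so it is spanning. ∎

*Proof of Theorem D.* Uniqueness and the degree bounds are Lemma 2. We may assume $b\ge g+3$.

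Note that a point of $\Gamma$ whose image lies on $X_A$ and is not special must itself lie on $X$. The same holds for $X_B$. So passing from a projection to $X$ adds at most $g$ exceptional points.

First let $a=g+2$. We show by induction on $b$ that $X$ exists and that $X_A$ contains the images of all but at most $2200m$ points. The case $b=g+3$ is Proposition 8.

For larger $b$, take any $y\in\Gamma$ and apply the induction hypothesis to $(A,B(-y))$ on $\Gamma\setminus\{y\}$. The resulting curve contains at least $d-1-2200m-g\ge a+b+5g$ points. Lemma 9 gives $X$, with the same image in $\mathbb P_A$. By uniqueness, $X$ does not depend on $y$. We can therefore choose $y$ with image on $X_A$, and the bound $2200m$ is preserved.

For $a=g+2$ and every $b\ge g+3$, it follows that $X_B$ contains the images of all but at most $2201m$ points. Now fix $b$ and induct on $a$ in the same way, with the factors exchanged, preserving this bound for $X_B$. Then $X$ contains all but at most $2202m$ points of $\Gamma$. ∎

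## 5. Points in projective space

Theorem D requires $d-a-b$ to be large. The Gale transform lets us dispense with this.

**Proposition 10.** *Let $\Gamma\subset\mathbb P^n$ be a homogeneous set of $d$ points in uniform position. Suppose that for some $l\ge1$,*
$$h_\Gamma(l+1)-h_\Gamma(l)=n+g,\qquad0\le g\le n-2,\qquad d-h_\Gamma(l+1)\ge g+2,$$
*and that $d\ge7000(g+1)$. Then $\Gamma$ lies on an irreducible curve of degree at most $n+g$. This curve can be chosen invariant under all semilinear automorphisms preserving $\Gamma$.*

*Proof.* Let $V\subset\mathbb K^\Gamma$ be the space of linear forms, evaluated at chosen representatives of the points. Put $Q=(V^{l+1})^\perp$. By uniform position, $V$, $V^l$ and $Q$ are MDS. Their dimensions satisfy
$$a=n+1\ge g+3,\qquad b=h_\Gamma(l)\ge a,\qquad c=d-h_\Gamma(l+1)\ge g+2,$$
and $d=a+b+c+g-1$. Since $VQ\subset(V^l)^\perp$,
$$\dim V\cdot V^l=a+b-1+g,\qquad\dim VQ\le d-b=a+c-1+g .$$
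So both $(V,V^l)$ and $(V,Q)$ satisfy $(*)$.

We have $\max(b,c)\ge(d-g+1)/3\ge2333m$. If $c\ge2333m$, apply Theorem D to $(V,V^l)$. Otherwise apply it to $(V,Q)$. In either case, project the spanning curve to $\mathbb P_V=\mathbb P^n$. The image has degree at most $n+g$ and contains a point of $\Gamma$.

The spaces $V^l\subset H^0(\mathcal O_\Gamma(l))$ and $Q\subset H^0(\mathcal O_\Gamma(l+1))^*$, and their multiplication by $V$, are intrinsic. The spanning curve is unique, so its image is invariant under all semilinear automorphisms preserving $\Gamma$. By transitivity, it contains all of $\Gamma$. ∎

*Proof of Theorem B.* Part (1) is Proposition 10 with $l=1$ and $g=m-1$. Part (2) is Theorem D with $A=B=V$. ∎

## 6. Curves of high genus: proof of Theorem A

Let $C\subset\mathbb P^r$ satisfy the hypotheses of Conjecture 1, with $d\ge7000\alpha$. Put $n=r-1$. Let $\Gamma$ be the generic hyperplane section of $C$, over an algebraic closure of the function field of $(\mathbb P^r)^*$. It is in symmetric position.

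### The section lies on a curve of degree at most $n+\alpha-1$

Suppose it lies on no irreducible curve of that degree. Put $c_l=d-h_\Gamma(l)$ and $g_l=c_l-c_{l+1}-n$. We use two classical facts ([EH]; see [P, §2.1]):
$$p_a(C)\le\sum_{l\ge1}c_l,\qquad\text{and}\qquad g_l\ge0\ \text{ if }c_{l+1}>0 .$$

Since $\alpha-1\le n-2$, Proposition 10 shows that for each $l$ we have $c_{l+1}=0$, or $g_l\ge\alpha$, or $c_{l+1}\le g_l+1$. Hence $c_{l+1}\le\varphi(c_l)$, where
$$\varphi(x)=\max\Big(0,\ x-n-\alpha,\ \Big\lfloor\frac{x-n+1}2\Big\rfloor\Big).$$
The function $\varphi$ is nondecreasing, and it equals $x-n-\alpha$ for $x\ge n+2\alpha$. As $c_1=(\lambda-1)(n+\alpha)+\varepsilon+\alpha$, induction gives
$$c_l\le(\lambda-l)(n+\alpha)+\varepsilon+\alpha\qquad(1\le l\le\lambda).$$
Since $\varepsilon<n+\alpha$, we have $\varphi(\varepsilon+\alpha)=\mu$ and $\mu\le\alpha\le n-1$. Thus $c_{\lambda+1}\le\mu$ and $c_{\lambda+2}=0$. Summing gives $p_a(C)\le\pi_\alpha(d,r)$, a contradiction.

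So $\Gamma$ lies on an irreducible nondegenerate curve of degree $e\le n+\alpha-1\le2n-2$. By Castelnuovo's bound, its geometric genus $\gamma$ satisfies $\gamma\le e-n\le\alpha-1$.

### These curves sweep out a surface

The argument is in the spirit of the method of foci [CC]. Spreading out, we obtain:

- a variety $T$, étale over $(\mathbb P^r)^*$;
- a smooth family of irreducible projective curves $\mathcal X\to T$;
- a map $F\colon\mathcal X\to\mathbb P^r$ sending each fibre $X_t$ birationally onto a curve of degree $e$ in the hyperplane $H_t$;
- sections $p_1,\dots,p_d$ mapping to the points of the transverse intersection $C\cap H_t$.

We show that $dF$ has generic rank $2$.

Fix a general $t$. Write $X=X_t$, $H=H_t$, $f=F|_X$, $L=f^*\mathcal O(1)$ and $V=H^0(\mathcal O_H(1))$. Let $N$ and $N_0$ be the quotients of $f^*T_{\mathbb P^r}$ and $f^*T_H$ by the saturation of $T_X$. There is an exact sequence
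$$0\to N_0\to N\to L\to0 .$$
Each $\xi\in T_tT\cong V$ gives a section $\sigma_\xi\in H^0(N)$ whose image in $H^0(L)$ is $\xi$.

The point $F(p_i)$ moves along $C$. So every $\sigma_\xi(p_i)$ lies in the line of $N_{p_i}$ determined by the tangent to $C$, and this line maps isomorphically to $L_{p_i}$. Consequently the section
$$\theta=\xi'\sigma_\xi-\xi\sigma_{\xi'}\in H^0(N_0\otimes L)$$
vanishes at every $p_i$. It vanishes doubly at those $p_i$ where both $\xi$ and $\xi'$ vanish.

Take distinct $\xi,\xi'$ in a basis of $V$ dual to $p_1,\dots,p_{n+1}$. Then $\theta$ has at least $d+n-1$ zeros, counted with multiplicity.

Suppose $\theta\ne0$. Let $Z$ consist of $n-2$ general points of $X$, and let $u=(u_1,u_2,u_3)$ be a basis of $V(-Z)$. The formula $\eta\mapsto\det(u,du,\eta(u))$ on $V^*\otimes L$ kills the Euler and tangent directions, and $u\wedge du$ vanishes doubly on $Z$. So it defines a map
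$$N_0\to L^3\otimes\omega_X(-2Z).$$
The image of $\theta$ is nonzero. Indeed, at a fixed general point of $X$, the tangent line and $\theta$ span a plane in $H$, and this plane misses the span of a general $Z$. Counting zeros gives
$$d+n-1\le4e+2\gamma-2-2(n-2)\le2n+6\alpha-4 .$$
Thus $d\le n+6\alpha-3$. This is impossible, since $d>2n$ and $d\ge7000\alpha$.

Hence all these sections $\theta$ vanish. The $\sigma_\xi$ therefore span a line at a general point of $X$, and $dF$ has generic rank $2$.

The closure of $F(\mathcal X)$ is an irreducible surface containing $C$. By Bertini's theorem, its general hyperplane section is reduced and irreducible, so it equals $F(X_t)$. The surface has degree $e\le r+\alpha-2$. ∎

## 7. Sumsets: proof of Theorem C

Take $\mathbb K=\mathbb C$ and
$$\Gamma=\{[\zeta^x]_{x\in\Lambda}:\zeta^p=1\}\subset\mathbb P^{k-1}.$$
Forms of degree $l$ restrict to the span of the characters indexed by the $l$-fold sumset of $\Lambda$. Chebotarev's theorem says that every square submatrix of $(e^{2\pi ixy/p})_{x,y\in\mathbb Z/p}$ is invertible. Hence $\Gamma$ is in uniform position, and $h_\Gamma(2)=|\Lambda+\Lambda|$. The group $G$ of $p$-th roots of unity acts diagonally on $\mathbb P^{k-1}$ and transitively on $\Gamma$.

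Proposition 10, with $l=1$ and $n=k-1$, gives a $G$-invariant irreducible curve containing $\Gamma$, of degree $e\le k-1+g<p$. By Castelnuovo's bound its normalization $\widetilde X$ has genus at most $g$. The group $G$ acts faithfully on $\widetilde X$.

Since $p>84g$, Hurwitz's bound excludes genus at least $2$. In genus $1$, $G$ would act by translations preserving a line bundle of degree $e$. This would force $p\mid e$, which is impossible. So $\widetilde X=\mathbb P^1$, and in a suitable coordinate $\zeta$ acts by $t\mapsto\zeta^jt$ with $j\not\equiv0\pmod p$.

The coordinate indexed by $x\in\Lambda$ pulls back to a nonzero polynomial in $t$ of degree at most $e$, which is an eigenvector for $G$. Since $e<p$, it is a multiple of a monomial $t^{e_x}$ with $0\le e_x\le e$. Comparing eigenvalues gives
$$x-x'\equiv j(e_x-e_{x'})\pmod p\qquad(x,x'\in\Lambda).$$
So $\Lambda$ lies in a progression of difference $j$ with $e+1\le k+g$ terms.

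Finally, if $k\le p/7000$ and $|\Lambda+\Lambda|\le3k-4$, then $0\le g\le k-3$ by the Cauchy–Davenport theorem, and all the hypotheses hold. ∎
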